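# Smooth Initial Data Can Generate a Dense Set of Shocks for Hyperbolic Systems of Two Conservation Laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** The paper shows that entropy solutions of one-dimensional hyperbolic systems enjoy no partial regularity, even for small and infinitely differentiable initial data. We consider any genuinely nonlinear system of two conservation laws satisfying the interaction condition of Glimm and Lax, for instance isentropic gas dynamics. We construct a $C^\infty$ initial datum whose entropy solution has shocks dense in an unbounded wedge of the $(t,x)$-plane. Hence the countable family of curves given by the structure theorems for BV solutions can be dense in an open set when the datum is smooth. This cannot happen for a convex scalar law.

2020 *Mathematics Subject Classification:* 35L65, 35L67, 35B65.

## 1. Introduction

We study the Cauchy problem for a system of two conservation laws
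$$u_t+f(u)_x=0,\qquad u(0,x)=\overline u(x),\tag{1.1}$$
where $f$ is of class $C^\infty$ near a state $u_*\in\mathbb R^2$. The datum is close to $u_*$ and has small total variation. By *the entropy solution* we mean the unique limit of front tracking approximations [7], which is also the vanishing viscosity limit [4]. We make two assumptions.

**(H1)** The system is strictly hyperbolic, with eigenvalues $\lambda_1<\lambda_2$, and both characteristic fields are genuinely nonlinear at $u_*$.

We identify a state with its Riemann coordinates $(z,w)$. They vanish at $u_*$, are oriented so that $\partial_z\lambda_1>0$ and $\partial_w\lambda_2>0$, and for smooth solutions satisfy
$$z_t+\lambda_1z_x=0,\qquad w_t+\lambda_2w_x=0 .$$
Shock and rarefaction curves have second order contact. Thus the left and right states of an admissible shock satisfy
$$\begin{aligned}&\text{1-shock:}& z^l&>z^r,& w^l-w^r&=k_1(z^l,w^l,z^r)\,(z^l-z^r)^3,\\ &\text{2-shock:}& w^l&>w^r,& z^l-z^r&=k_2(z^r,w^r,w^l)\,(w^l-w^r)^3,\end{aligned}\tag{1.2}$$
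with smooth functions $k_1,k_2$.

**(H2)** $k_1(0)>0$ and $k_2(0)>0$.

This is the classical condition of Smoller–Johnson [20] and Glimm–Lax [17]: two weak shocks of the same family emit a rarefaction of the other family when they merge.

The structure theorems of DiPerna [14], Liu [18] and Bressan–LeFloch [9] say that $u$ is continuous outside countably many Lipschitz shock curves and countably many points. They were extended to piecewise genuinely nonlinear fields by Bianchini and Yu [6], and to balance laws by Ancona, Caravenna and Marson [2]. These theorems give no information on the *closure* of the set of shocks. In particular they leave open whether a solution with smooth datum is smooth, or at least continuous, on an open dense set. We show that the answer is negative.

**Theorem 1.** *Assume (H1)–(H2), and let $m\in\mathbb N$, $\rho>0$. There exist a datum $\overline u\in C^\infty(\mathbb R;\mathbb R^2)$, with $\overline u'$ compactly supported and*
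$$\|\overline u-u_*\|_{C^m}+\operatorname{Tot.Var.}\overline u<\rho,$$
*and numbers $T_0>0$, $a<b$, with the following property. For every $t\ge T_0$, the jump points of the entropy solution $u(t,\cdot)$ are dense in $(at,bt)$.*

*One can also take $\overline u-u_*$ compactly supported, with the same conclusion for $T_0\le t\le 2T_0$.*

In particular, the shock curves are dense in the wedge $\{t>T_0,\ at<x<bt\}$, and $u$ is not continuous on any open subset of it.

### 1.1. Known results on solutions with smooth data

- For a uniformly convex scalar law and *every* smooth datum, the solution is smooth outside a closed set covered by countably many Lipschitz curves (Dafermos [11], [12, Chapter 11]). Infinitely many shocks may appear, but they are nowhere dense. For generic smooth data they are locally finite in number (Schaeffer [19]). Dafermos and Geng [13] studied regularity for a special $2\times2$ system with $k_1\equiv k_2\equiv0$.
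- Caravenna and Spinolo [10] found a $3\times3$ system for which an open set of smooth data produces infinitely many shocks in a compact set. The pattern they exhibit accumulates where two shocks merge.
- Solutions with dense shocks were constructed by Bressan and Coclite [8] and by Ghoshal and Jana [16]. In those examples the initial datum is already irregular.

The decay of positive waves [17], the pointwise structure [9] and the SBV regularity [5] all pass from convex scalar laws to genuinely nonlinear systems. By Theorem 1, partial regularity does not, already for two equations.

Our data are highly degenerate, and we make no claim about generic data. We do not treat source terms, the full $3\times3$ Euler system, or other signs in (H2).

### 1.2. Motivating models

Take the $p$-system
$$v_t-\mathrm u_x=0,\qquad \mathrm u_t+p(v)_x=0,\qquad p'<0<p''.$$
Let $c=\sqrt{-p'}$ and $h'=-c$. Up to constants, $z=\mathrm u-h(v)$ and $w=\mathrm u+h(v)$. Across a shock, $[\mathrm u]<0$ and $[\mathrm u]^2=-[p][v]$, so that
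$$[\mathrm u]^2-[h]^2=\tfrac1{12}(c')^2[v]^4+O(|[v]|^5).$$
From left to right, the coordinate of the family of the shock drops by $|[\mathrm u]|+|[h]|$, and the other one drops by $|[\mathrm u]|-|[h]|$. Hence $k_1(0)=k_2(0)=(c')^2/(192c^4)>0$.

The Eulerian formulation has the same wave curves. Theorem 1 therefore applies to isentropic gas dynamics for every $\gamma\ge1$ and to the shallow water equations. The case $p''<0$ follows by changing the signs of $v$ and $\mathrm u$. This covers nonlinear elasticity near any strain where the second derivative of the stress is not zero.

### 1.3. Outline of the construction

A 1-shock, called the *main shock*, runs into two smooth compression waves, one for each family. When it absorbs the 1-compression it emits a 2-rarefaction, by (H2). The 2-compression simply passes through it.

We make both waves focus exactly on the main shock, at a Cantor set of times. The gaps of this set shrink so fast that the waves are $C^\infty$ at all earlier times. On the Cantor set only the 1-compression carries mass, while in each gap the 2-compression prevails. The emitted wave is then a rarefaction cut by one shock for each gap. As it spreads, these shocks become dense in an interval.

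There are two difficulties. The position of the main shock depends on the solution, and this is handled by a fixed point argument in §3. Moreover, the emitted shocks reflect waves, which could cancel smaller shocks or open shock-free fans between them. This is excluded in §4, by means of the approximations described in §2.

## 2. Piecewise constant approximations

We choose small positive parameters in the order $\sigma,\theta,\delta,\varepsilon$, each one small depending on the previous ones. Constants $c,C>0$ and symbols $O(\cdot)$ may depend on $f$ and $\sigma$, unless otherwise stated. They never depend on $\theta,\delta,\varepsilon$. We write $o(1)$ for a quantity which vanishes as $\varepsilon\to0$, uniformly on bounded time intervals.

### 2.1. Shock curves

For $I=[p,q]$ set $\Phi_I(z)=z+k_2(z,p,q)(q-p)^3$, and let $\Phi_\emptyset$ be the identity. Thus $z^l=\Phi_{[w^r,w^l]}(z^r)$ across a 2-shock.

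**Lemma 2.** *Near the origin the following hold.*

1. *$\Phi_I$ is increasing, $\Phi_I(z)\ge z$, and $\Phi_I'\le1+C|I|^3$.*
2. *If $I'\subset I$ and $|I|-|I'|\le e$, then $|\Phi_I-\Phi_{I'}|\le C|I|^2e$.*
3. *If $I_1,\dots,I_n$ are non-overlapping subintervals of $J$, in increasing order, then $\Phi_{I_n}\circ\dots\circ\Phi_{I_1}\le\Phi_J$.*

*Proof.* Items 1 and 2 are immediate. The smooth function
$$\Phi_{[p,p+a+a']}(z)-\Phi_{[p+a,p+a+a']}\circ\Phi_{[p,p+a]}(z)$$
vanishes when $aa'=0$, and its Taylor expansion in $(a,a')$ starts with $3k_2(z,p,p)\,aa'(a+a')$. So it equals $aa'(a+a')(3k_2+O(a+a'))$, which is nonnegative for $a,a'\ge0$. This proves item 3 when the intervals fill $J$. In general, insert the missing intervals; by item 1 this only increases the composition. ∎

Let $u_L=u_*$, and let $u_R=(z_R,w_R)$, with $z_R=-\sigma$, be joined to $u_L$ by a 1-shock of speed $s_0$. Write the first line of (1.2) as
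$$w^r=\Psi(z^l,w^l,z^r).$$
At $(0,0,z_R)$, with constants independent of $\sigma$,
$$\partial_{z^l}\Psi=-\chi<0,\qquad \chi+|\partial_{w^l}\Psi-1|+|\partial_{z^r}\Psi|=O(\sigma^2).\tag{2.1}$$

### 2.2. The algorithm

We use front tracking for $2\times2$ systems, which needs no non-physical fronts [15], [3]. The size of a 1-wave is the jump of $z$, and the size of a 2-wave is the jump of $w$.

Every Riemann problem is solved with the exact wave curves. A new rarefaction of size larger than $\varepsilon$ is divided into a *fan* of fronts of size at most $\varepsilon$. A rarefaction front is never divided again. Shocks travel with their Rankine–Hugoniot speed, and rarefaction fronts with the characteristic speed of their right state. Speeds are perturbed by less than $\varepsilon$, so that only two fronts meet at a time.

We recall the standard facts, valid for small total variation. See [7, Chapters 7–9], and [1], [3] for the number of interactions.

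- The approximation $u^\varepsilon$ has finitely many fronts and interactions in bounded time. Rarefaction fronts have size at most $C\varepsilon$, and two of them in the same family do not meet.
- When fronts of different families cross, each size is multiplied by $1+O(\text{size of the other front})$.
- When fronts of the same family with sizes $a,a'$ meet, the outgoing sizes differ from $a+a'$ and $0$ by $O(|aa'|(|a|+|a'|))$.
- As $\varepsilon\to0$, $u^\varepsilon(t,\cdot)$ converges in $L^1_{loc}$ to the entropy solution, locally uniformly in $t$.
- The entropy solution satisfies the convex entropy inequalities, has finite speed of propagation, and depends continuously on the datum in $L^1_{loc}$.

### 2.3. Interaction estimates near the main shock

Until §4.6 the initial time is $t=-1$, and the data have the following form. They equal $u_R$ for $x>-s_0$. For $x<-s_0$ they are continuous, with $z,w$ nonincreasing and total variation at most $5\delta$, and they equal $u_L$ near $-s_0$. We approximate them by sampling, so that all jumps except the one at $-s_0$ are smaller than $\varepsilon$.

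The Glimm interaction potential is initially $O(\delta)$. Therefore the main shock persists as a single front $x=S^\varepsilon(t)$. The total strength of the other fronts is $O(\delta)$, and so is the total amount of waves created by interactions. Consequently $u^\varepsilon=u_L+O(\delta)$ on the left of $S^\varepsilon$, and $u^\varepsilon=u_R+O(\delta)$ in
$$D^\varepsilon=\{x>S^\varepsilon(t)\}.$$
Moreover
$$|\dot S^\varepsilon-s_0|\le L:=C_0\delta,\qquad \lambda_1(u_R)+c\le s_0\le\lambda_1(u_L)-c .\tag{2.2}$$
For $t<-1$ we set $S^\varepsilon(t)=s_0t$, and $u^\varepsilon=u_R$ in $D^\varepsilon$.

### 2.4. Approximate characteristics

We use a variant of the approximate characteristics of Glimm and Lax [17]. An *$i$-characteristic* is a polygonal line $x=\xi(t)$, drawn backward in time, such that
$$|\dot\xi-\lambda_i(u^\varepsilon(t,\xi(t)))|\le C\varepsilon .$$
It avoids interaction points and crosses the fronts of the other family transversally.

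By the Lax inequalities, an $i$-shock repels such a line as time decreases, up to the error $\varepsilon$ in the speed. The slope of an adjacent $i$-rarefaction front is itself an allowed slope. So $\xi$ can be drawn without touching any $i$-front, unless it lies between two fronts of a fan and is driven to its center. In that case we use the freedom in the slope to cross the remaining fronts of the fan, arbitrarily close to the center. We say that $\xi$ *leaves the fan*, on the left or on the right as we choose.

Unless otherwise stated, fans are left on the left, and two $i$-characteristics which meet coincide at all earlier times. A 2-characteristic in $D^\varepsilon$ is stopped when it reaches $S^\varepsilon$, at its *landing time*. By (2.2), all other characteristics move away from $S^\varepsilon$ at a rate at least $c$ as time decreases.

We need two properties.

**(C1)** *Suppose the shocks of the other family near an $i$-characteristic have strength at most $a$. Then the $i$-th Riemann coordinate oscillates along it by at most $C\delta a^2$.*

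Indeed, this coordinate changes by a cubic amount at each shock crossed, and the total strength crossed is $O(\delta)$. Away from the main shock, a fan is created only when two shocks merge. Its size is cubic in their strengths, and after leaving it the line crosses either the two incoming shocks or the outgoing one.

There is one exception to (C1). Arbitrarily close to its landing point, a 2-characteristic may leave a fan centered on $S^\varepsilon$. This changes $w$ by at most $C$ times the strength of the front which hits the main shock there.

**(C2)** *Let $\xi_1\le\xi_2$ be $i$-characteristics in $D^\varepsilon$. Let $V(\tau)$ be the total strength of the fronts of the other family lying between them at time $\tau$. Then*
$$\int_s^tV\,d\tau\le C\delta\max_{[s,t]}(\xi_2-\xi_1).$$

Indeed, these fronts cross each translate $\xi_1+y$ in one direction only, with relative speed at least $c$. Their total strength at the crossings is $O(\delta)$. It remains to integrate in $y$.

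## 3. Existence of waves focusing on the main shock

### 3.1. The Cantor set

Fix a smooth function $\varphi$ on $[0,1]$ with integral 1. We take it symmetric about $1/2$, nondecreasing on $[0,1/2]$, equal to $e^{-1/y}$ near $y=0$, and constant near $1/2$. Let $F:[0,1]\to[0,1]$ be the inverse of $y\mapsto\int_0^y\varphi$, and set
$$c_\varphi=\int_{1/2}^1\big(F-\tfrac12\big)=\int_0^{1/2}\big(\tfrac12-F\big)>0 .$$
We require $\sigma$ to be so small that the sum in (2.1) is less than $c_\varphi/10$.

Define
$$\eta_n=\theta\delta\,3^{-n}\quad(n\ge0),\qquad\qquad \ell_n=\delta^{2^{n+3}}\quad(n\ge-1).$$
Note that $\ell_{n+1}=\ell_n^2$. Start from $[0,\delta]$. At stage $n\ge0$, remove a central open interval of length $\eta_n$ from each of the $2^n$ remaining intervals. The removed intervals are the *gaps of level $n$*. What is left is a Cantor set $K$ of measure $(1-3\theta)\delta$. We also call $(-\infty,0)$ and $(\delta,\infty)$ gaps.

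Let $T(0)=0$, let $T'=0$ on $K$, and set
$$T'(\alpha)=\frac{\ell_n}{\eta_n}\,\varphi\Big(\min\Big\{\frac{\operatorname{dist}(\alpha,K)}{\eta_n},\frac12\Big\}\Big)$$
on the gaps of level $n$. On the unbounded gaps use the same formula with $n=0$. Since
$$\sum_n2^n\ell_n\eta_n^{-j}<\infty\qquad\text{for every }j,\tag{3.1}$$
$T$ is a smooth increasing homeomorphism of $\mathbb R$. It maps each gap of level $n$ onto a *time gap* of length $\ell_n$. Put $\mathcal Z=T(K)$ and $t_*=T(\delta)\le2\ell_0$. We claim that
$$|T(\alpha)-T(\alpha')|\le2\ell_n\quad\Longrightarrow\quad|\alpha-\alpha'|\le C\delta2^{-n}\qquad(n\ge1).\tag{3.2}$$
It suffices to show that $T$ increases by at least $\ell_n$ on any interval of length $3\delta2^{-n}$. This is clear if the interval contains a gap of level $n$. Otherwise it contains a piece of length $\delta2^{-n}$ of a single gap, which is unbounded or of lower level. On the middle half of this piece, $T$ increases by at least $c\,\ell_{n-1}2^{-n}e^{-2^{n+2}}\ge\ell_n$.

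Finally, let
$$W(\alpha)=\int_0^\alpha\mathbf 1_{\mathbb R\setminus K}.$$
This is an increasing homeomorphism of $\mathbb R$, with $W(\delta)=3\theta\delta$. Choose smooth functions $Z,Y$ with $0\le Z',Y'\le1$ such that

- $Z=0$ on $(-\infty,-2\delta]$, $Z'=1$ on $[-\delta,\delta]$, and $Z'=0$ on $[2\delta,\infty)$;
- $Y=0$ on $(-\infty,-\theta\delta]$, $Y'=1$ on $[0,3\theta\delta]$, and $Y'=0$ on $[4\theta\delta,\infty)$.

### 3.2. Smooth waves focusing on a given curve

Let $\mathcal S$ be the set of Lipschitz curves $S$ on $[-1,\infty)$ with $S(-1)=-s_0$ and $|\dot S-s_0|\le L$. It is convex, and compact for locally uniform convergence.

Given $S\in\mathcal S$, define $\widetilde S$ on $\mathbb R$ as follows. On $\mathcal Z$ let $\widetilde S=S$. On a bounded time gap $(t_0,t_1)$, let $\widetilde S$ be the chord of $S$ plus $2L(t-t_0)(t_1-t)/(t_1-t_0)$. Continue it with slope $s_0-L$ for $t<0$, and with slope $s_0+L$ for $t>t_*$. Then
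$$|\widetilde S'-s_0|\le3L,\qquad\qquad 0\le\widetilde S(t)-S(t)\le4L\operatorname{dist}(t,\mathcal Z)\quad(t\ge-1).\tag{3.3}$$

**Lemma 3.** *For each $S\in\mathcal S$ there is a continuous function $U=U^S$ on $\{t\in\mathbb R,\ x\le\widetilde S(t)\}$ which is a $C^\infty$ solution of the system on $\{x<\widetilde S(t)\}$ and has the following properties.*

1. *Its components $z,w$ are nonincreasing in $x$, with $0\le z\le4\delta$ and $0\le w\le10\theta z$. It is constant for $x\le-C(1+|t|)$. For $t\le-1$ it equals $u_L$ where $x\ge\lambda_1(u_L)t+C\delta$.*
2. *For $t\ge-1$, its trace $(z^-(t),w^-(t))=U(t,S(t))$ has the form*
$$z^-(t)=Z(T^{-1}(t')),\qquad w^-(t)=Y(W(T^{-1}(t''))),\tag{3.4}$$
*where $|t'-t|+|t''-t|\le C\delta\operatorname{dist}(t,\mathcal Z)$. Moreover $z^-$ is nondecreasing.*
3. *The map $S\mapsto U^S(-1,\cdot)$ is continuous for the distance of $L^1(-\infty,-s_0)$.*

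*Proof.* **Step 1: Characteristic coordinates.** We use the hodograph method. Set $z=Z(\alpha)$ and $w=Y(\beta)$, and look for functions $t(\alpha,\beta)$, $x(\alpha,\beta)$ with
$$dt=-A\,d\alpha+B\,d\beta,\qquad dx=-\lambda_2A\,d\alpha+\lambda_1B\,d\beta .\tag{3.5}$$
The lines $\alpha=\text{const}$ are then mapped to 1-characteristics, and the lines $\beta=\text{const}$ to 2-characteristics. So $(z,w)$ solves the system wherever $(t,x)$ are coordinates. Both forms in (3.5) are closed exactly when
$$B_\alpha=-A_\beta=pB+qA,\qquad p=\frac{Z'\,\partial_z\lambda_1}{\lambda_2-\lambda_1}\ge0,\qquad q=\frac{Y'\,\partial_w\lambda_2}{\lambda_2-\lambda_1}\ge0 .\tag{3.6}$$
This is a linear system with smooth coefficients. On the curve $\Gamma=\{\beta=W(\alpha)\}$ we prescribe
$$A=T'(\alpha)\,\frac{\lambda_1-\widetilde S'(T(\alpha))}{\lambda_2-\lambda_1},\qquad B=T'(\alpha)\,\frac{\lambda_2-\widetilde S'(T(\alpha))}{\lambda_2-\lambda_1}\tag{3.7}$$
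for $\alpha\notin K$, and $A=B=0$ for $\alpha\in K$. By (2.2) and (3.3), the values (3.7) are positive.

**Step 2: Smoothness.** The curve $\Gamma$ is only Lipschitz, but over each gap $G$ it lies on a line of slope 1. On that line take the data (3.7) over $G$, and zero elsewhere. These data are smooth, since $\varphi$ is flat at its endpoints. Let $(A^G,B^G)$ be the corresponding smooth solution of (3.6) on $\mathbb R^2$.

If $G=(\alpha_0,\alpha_1)$, then by the domain of dependence this solution vanishes on the quadrants
$$\{\alpha\le\alpha_0,\ \beta\le W(\alpha_0)\}\qquad\text{and}\qquad\{\alpha\ge\alpha_1,\ \beta\ge W(\alpha_1)\}.$$
These contain the rest of $\Gamma$. For a gap of level $n$, the $C^j$ norm of the solution on a fixed compact set is at most $\ell_n\eta_n^{-j-1}$ times a constant independent of $G$ and $S$. By (3.1), $(A,B)=\sum_G(A^G,B^G)$ is a $C^\infty$ solution of (3.6) with the prescribed values on $\Gamma$.

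Integrate (3.5), with $(t,x)=(0,S(0))$ at the origin. Along $\Gamma$ we have $dt=T'd\alpha$ and $dx=\widetilde S'(T)T'd\alpha$ almost everywhere. Therefore $(t,x)=(T(\alpha),\widetilde S(T(\alpha)))$ on $\Gamma$.

**Step 3: Invertibility.** On $P=\{\beta\le W(\alpha)\}$ the system reads
$$\begin{aligned}A(\alpha,\beta)&=A(\alpha,W(\alpha))+\int_\beta^{W(\alpha)}(pB+qA)(\alpha,\beta')\,d\beta',\\ B(\alpha,\beta)&=B(W^{-1}(\beta),\beta)+\int_{W^{-1}(\beta)}^\alpha(pB+qA)(\alpha',\beta)\,d\alpha'.\end{aligned}$$
Picard iteration gives $A,B\ge0$. Hence $A>0$ if $\alpha\notin K$, and $B>0$ if $\beta\notin W(K)$. If $\alpha\in K$, then $p>0$, and the first integral is positive for $\beta<W(\alpha)$. The same argument applies to $B$ when $\beta\in W(K)$. So $A,B>0$ in the interior of $P$, and $(t,x)$ is a local diffeomorphism there.

The two characteristics through a point of $P$ reach $\widetilde S$ at the times $T(\alpha)$ and $T(W^{-1}(\beta))$. Their speeds exceed $\widetilde S'$ by at least $c$. Therefore
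$$T(\alpha)-t\ \text{ and }\ T(W^{-1}(\beta))-t\quad\text{lie in}\quad\big[c(\widetilde S(t)-x),\ C(\widetilde S(t)-x)\big].\tag{3.8}$$
Fix $\bar t$. For each $\alpha\ge T^{-1}(\bar t)$ there is exactly one $\beta\le W(\alpha)$ with $t(\alpha,\beta)=\bar t$, and for smaller $\alpha$ there is none. Along this level curve,
$$\frac{d\beta}{d\alpha}=\frac AB>0,\qquad\frac{dx}{d\alpha}=-(\lambda_2-\lambda_1)A<0 .$$
By (3.8), $x$ runs from $\widetilde S(\bar t)$ to $-\infty$, and the map $(t,x)$ is proper on $P$. It is thus a homeomorphism of $P$ onto $\{x\le\widetilde S(t)\}$, and a diffeomorphism of the interiors. This defines $U$.

**Step 4: The three properties.** Monotonicity in $x$ follows from Step 3. If $w>0$, then $W(\alpha)\ge\beta>-\theta\delta$. In that case $z\ge\delta/2$, while $w\le5\theta\delta$. By (3.8), $U$ is constant far to the left. Also $U=u_L$ for $\alpha\le-2\delta$, and the line $\alpha=-2\delta$ is a straight characteristic ending at distance $O(\delta)$ from the origin. This proves item 1.

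Formula (3.4) follows from (3.3) and (3.8). The backward 1-characteristic from a point of $S$ stays on the left of $S$, so $z^-$ is nondecreasing.

Finally, each $(A^G,B^G)$ depends continuously on $S$, and the series converges uniformly with respect to $S$. So the map $(t,x)$ and its inverse depend continuously on $S$. Item 3 follows by dominated convergence. ∎

### 3.3. The fixed point

Given $S\in\mathcal S$, let $u^S$ be the entropy solution whose datum at $t=-1$ is $U^S(-1,x)$ for $x<-s_0$ and $u_R$ for $x>-s_0$. This datum has the form required in §2.3.

**Proposition 4.** *There is $S\in\mathcal S$ such that the approximations $u^\varepsilon$ of $u=u^S$ satisfy $S^\varepsilon=S+o(1)$ and*
$$\sup_{x<S^\varepsilon(t)}\big|u^\varepsilon(t,x)-U^S(t,\min\{x,S(t)\})\big|=o(1).\tag{3.9}$$

*Proof.* **Step 1: Choice of $S$.** For any $S$, a limit of the curves $S^\varepsilon$ belongs to $\mathcal S$, by (2.2). We have $u^S=u_L+O(\delta)$ on its left and $u^S=u_R+O(\delta)$ on its right. So this limit is determined by $u^S$; call it $\Sigma(S)$. By item 3 of Lemma 3 and the $L^1$ dependence on the data, $\Sigma:\mathcal S\to\mathcal S$ is continuous. The Schauder–Tychonoff theorem gives a fixed point $S$. Write $U=U^S$.

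**Step 2: $u=U$ on the left of $S$.** We use the relative entropy method [12, Chapter 5]. A strictly hyperbolic $2\times2$ system has a strictly convex entropy $\mathcal E$ near $u_*$. Let $\mathcal E(u|U)$ and $\mathcal F(u|U)$ be the relative entropy and its flux. By (2.2),
$$\mathcal F(u|U)-\dot S\,\mathcal E(u|U)=\tfrac12(u-U)^\top D^2\mathcal E(U)\,(Df(U)-\dot S)\,(u-U)+O(|u-U|^3)\ge0$$
on the left of $S$. For $r>0$, $U$ is Lipschitz on $\{x\le S(t)-r\}$ in bounded time intervals, and no relative entropy enters this region through its boundary. Gronwall's lemma gives $u=U$ there. Now let $r\to0$.

**Step 3: Uniform convergence.** Fix a bounded time interval. Let $d\le C\delta$ be the upper limit, as $\varepsilon\to0$, of the supremum of the left side of (3.9) on this interval. Since $U$ is uniformly continuous, the shocks on the left of $S^\varepsilon$ have strength at most $Cd+o(1)$.

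Follow backward characteristics down to $t=-1$, where the data are monotone. By (C1), $z^\varepsilon(t,\cdot)$ and $w^\varepsilon(t,\cdot)$ are nonincreasing on the left of $S^\varepsilon$, up to an error $C\delta d^2+o(1)$. Together with the $L^1$ convergence, this gives $|u^\varepsilon-U|\le C\delta d^2+o(1)$ at distance at least $r$ from $S^\varepsilon$, for each fixed $r>0$.

Now take a point closer to $S^\varepsilon$. Each backward characteristic from it reaches that distance, or the initial line, within a time $Cr$. Applying (C1) again and letting $r\to0$, we get $d\le C\delta d^2$. Hence $d=0$. ∎

## 4. Qualitative properties of the entropy solution

From now on $S$, $U$ and $u$ are those of Proposition 4. We write $z,w$ for the components of $u^\varepsilon$, and $z^+,w^+$ for their right traces on $S^\varepsilon$. The plan is the following.

- §4.1 estimates the distance between characteristics.
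- §4.2 shows that no 1-shock forms behind the main shock.
- §4.3 shows that the reflected waves are negligible at the scale of each gap.
- §4.4 shows that the characteristics emitted in a gap are absorbed.
- §4.5 proves the density of the jumps.
- §4.6 produces the main shock from a smooth datum and proves Theorem 1.

### 4.1. Preliminary estimates: distance between characteristics

Let $b_\varepsilon\le C\delta$ be the supremum of the strengths of the 1-shocks in $D^\varepsilon$. The main shock is not counted. Put $\kappa=b_\varepsilon^2+\varepsilon$. By (C1), $w$ oscillates by at most $C\kappa$ along a 2-characteristic, away from its landing point. Following 1-characteristics back to $t=-1$, we also find
$$|z-z_R|\le C\delta^3\qquad\text{in }D^\varepsilon.\tag{4.1}$$
The next lemma is a version of the spreading estimate of [17].

**Lemma 5.** *Let $\xi_1\le\xi_2$ be $i$-characteristics in $D^\varepsilon$ on $[s,t]$, and let $h=\xi_2-\xi_1$. Suppose the $i$-th Riemann coordinate oscillates by at most $e$ along each of them, where $\kappa\le e\le C\delta$. Let $\Delta$ be one of its values on $\xi_2$ minus one of its values on $\xi_1$. Then*
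$$\max_{[s,t]}h\le2\min\{h(s),h(t)\}+C(t-s)(|\Delta|+e),\tag{4.2}$$
$$-C\Big(\frac{h(s)}{t-s}+e\Big)\le\Delta\le C\Big(\frac{h(t)}{t-s}+e\Big).\tag{4.3}$$

*Proof.* Let $H=\max h$, and let $V$ be as in (C2). Let $N(\tau)$ be the sum of the cubes of the strengths of the $i$-shocks between the two lines. Then
$$\dot h=k(\tau)\Delta+O(e+V+N),\qquad c\le k\le C .$$
We claim that
$$\int_s^tN\,d\tau\le C\delta H+C(t-s)(e+|\Delta|^3).\tag{4.4}$$
For $i=1$ this is clear, because $N\le C\kappa$. For $i=2$, let $\bar w$ be a value of $w$ on $\xi_1$, and set
$$E=(w-\bar w)^2,\qquad Q=\int_{\bar w}^w2(y-\bar w)\lambda_2(z,y)\,dy .$$
Denote by $[\cdot]$ the right value minus the left value at a front, and by $\dot x$ its speed. Then
$$\frac d{d\tau}\int_{\xi_1}^{\xi_2}E\,dx=\sum_{\text{fronts}}\big([Q]-\dot x[E]\big)+O\big((|\Delta|+e)^3+\varepsilon\big).$$
A 2-front of strength $a$ travels with the mean value of $\lambda_2(z^r,\cdot)$ between $w^r$ and $w^l$, up to $O(a^2+\varepsilon)$. By genuine nonlinearity, a 2-shock therefore contributes at most $-ca^3+C\delta a(a^2+\varepsilon)$ to the sum. A 2-rarefaction front contributes $O(\varepsilon a)$, and a 1-front of strength $a$ contributes $O(\delta a)$. Integrating in time and using (C2), we obtain (4.4).

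Consequently, for $s\le\tau_1<\tau_2\le t$,
$$h(\tau_2)-h(\tau_1)=\Delta\int_{\tau_1}^{\tau_2}k+O\big(\delta H+(t-s)(e+|\Delta|^3)\big).$$
Absorbing the term $\delta H$ gives (4.2). For (4.3), take $\tau_1=s$ and $\tau_2=t$, insert (4.2), and use $|\Delta|\le C\delta$. ∎

Two one-sided estimates follow. First,
$$w(t,x)-w(t,x')\le C\Big(\frac{x-x'}{x-S^\varepsilon(t)}+\kappa\Big)\qquad\text{for }S^\varepsilon(t)<x'<x .\tag{4.5}$$
This is trivial if the fraction exceeds $1/2$. Otherwise both backward 2-characteristics stay away from $S^\varepsilon$ for a time $c(x-S^\varepsilon(t))$, and (4.3) applies.

Second, let $\xi$ be a 1-characteristic in $D^\varepsilon$ defined up to time $\bar t$. Then
$$w(\tau,\xi(\tau))-w(\tau',\xi(\tau'))\le C\Big(\frac{\tau'-\tau}{\bar t-\tau}+\kappa\Big)\qquad\text{for }\tau<\tau'<\bar t .\tag{4.6}$$
Again we may assume that the fraction is small. Follow the 2-characteristic from the second point back to time $\tau$, and use (4.5) together with $\xi(\tau)-S^\varepsilon(\tau)\ge c(\bar t-\tau)$.

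### 4.2. Absence of 1-shocks behind the main shock

By (H2), merging 2-shocks reflect only rarefactions. Compressions are reflected when a 2-shock decays, and (4.6) limits the rate of this decay. We show that they reach the main shock before they can break.

Draw two 1-characteristics $\xi_1<\xi_2$ in $D^\varepsilon$ backward from a time $\bar t$. They may have the same endpoint at $\bar t$. We let $\xi_1$ leave fans on the right and $\xi_2$ on the left. If they meet, we stop them. If they lie in the same fan, we let both run into its center and stop them there. Let $t_-\ge-\infty$ be the stopping time.

Write $z_j,w_j$ for the traces on $\xi_j$, and $h=\xi_2-\xi_1$. In all cases $z_1(t_-+)\le z_2(t_-+)$. As time increases, crossing a 2-shock replaces $z_j$ by $\Phi_I(z_j)$, where $I$ is the range of $w$ across the shock. The only other changes of $z_j$ occur where fans are left. These decrease $z_1$ and increase $z_2$. In particular $z_2$ is nondecreasing.

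**Lemma 6.** *For $t_-<s<\bar t$,*
$$z_1(s)-z_2(\bar t-)\le C\delta^2\Big(\frac{h(s)}{\bar t-s}+\kappa\Big).$$

*Proof.* By (4.1) we may assume that $h(s)/(\bar t-s)$ is smaller than a fixed small constant. Since $|\dot h|\le C\delta$, the quantity
$$M=\sup_{t_-<\tau\le s}\frac{h(\tau)}{\bar t-\tau}$$
is then small as well.

**Step 1: Matching the 2-shocks.** From each point $(t,\xi_2(t))$ not on a front, draw a backward 2-characteristic. It meets $\xi_1$ at a time $\pi(t)$ such that
$$\pi(t)<t<\pi(t)+\Lambda h(\pi(t)),$$
where $\Lambda$ is a constant. Moreover $w_2(t)=w_1(\pi(t))+O(\kappa)$. The map $\tau\mapsto\tau+\Lambda h(\tau)$ is increasing, and is less than $\bar t$ for $\tau\le s$.

Let $\tau_1<\dots<\tau_n\le s$ be the times at which $\xi_1$ crosses a 2-shock. At $\tau_j$ the trace $w_1$ jumps up, from $p_j$ to $q_j$. Set $I_j=[p_j,q_j]$ and
$$t_j=\inf\{t:\pi(t)>\tau_j\}.$$
The times $t_j$ are nondecreasing in $j$, and $\tau_j\le t_j\le\tau_j+\Lambda h(\tau_j)$. For $t$ near $t_j$ we have $|\pi(t)-\tau_j|\le Ch(\tau_j)$. Thus (4.6) gives, with $e=C(M+\kappa)$,
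$$w_2(t_j-)\le p_j+e,\qquad w_2(t_j+)\ge q_j-e .$$
Put $I_j'=[p_j+e,q_j-e]$ if $|I_j|>2e$, and $I_j'=\emptyset$ otherwise. If $I_j'\ne\emptyset$, then at time $t_j$ the line $\xi_2$ crosses a 2-shock whose range contains $I_j'$.

If $j<j'$ and $t_j=t_{j'}$, then $\tau_{j'}-\tau_j\le\Lambda h(\tau_j)$, and (4.6) gives $q_j\le p_{j'}+e$. So the intervals $I_j'$ assigned to the same shock do not overlap, and are in increasing order.

**Step 2: Comparison of $z_1$ and $z_2$.** For $\tau\le s$, the value $z_1(\tau)$ is at most the image of $z_2(t_-+)$ under the composition of the maps $\Phi_{I_j}$ with $\tau_j\le\tau$. Replace each $I_j$ by $I_j'$. By items 1 and 2 of Lemma 2, this changes the image by at most $Ce\sum|I_j|^2\le C\delta^2e$. By items 1 and 3, the new image is at most $z_2(\tau+\Lambda h(\tau))$. Hence, except at finitely many times,
$$z_1(\tau)\le z_2(\tau+\Lambda h(\tau))+C\delta^2(M+\kappa).\tag{4.7}$$

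**Step 3: Bound on $M$.** With $V$ as in (C2),
$$\dot h\ge-C(z_1-z_2)^+-CV-C\kappa .$$
Fix $t\in(t_-,s)$, and let $H=\max_{[t,s]}h\le M(\bar t-t)$. Since $z_2$ is monotone, (4.1) gives
$$\int_t^s\big(z_2(\tau+\Lambda h(\tau))-z_2(\tau)\big)\,d\tau\le C\delta^3H .$$
Together with (4.7) and (C2), this yields $h(t)\le h(s)+C(\delta M+\kappa)(\bar t-t)$. Therefore
$$M\le\frac{2h(s)}{\bar t-s}+C\kappa .$$
Insert this bound in (4.7) and use the monotonicity of $z_2$. ∎

**Proposition 7.** *One has $b_\varepsilon\le\varepsilon$, and hence $\kappa\le2\varepsilon$.*

*Proof.* Take a point at time $\bar t$ on a 1-shock of strength $a$ in $D^\varepsilon$, away from interactions. Draw $\xi_1,\xi_2$ from this point, one on each side of the shock. For $s$ close to $\bar t$ we have $z_1(s)-z_2(\bar t-)=a$ and $h(s)\le C(a+\varepsilon)(\bar t-s)$. Lemma 6 gives $a\le C\delta^2(a+b_\varepsilon^2+\varepsilon)$. Take the supremum over all such shocks, and recall that $b_\varepsilon\le C\delta$. ∎

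By Propositions 4 and 7, all fronts hitting the main shock have strength $o(1)$. So along a 2-characteristic with landing time $\tau$,
$$w=w^+(\tau)+o(1),\qquad w^+(\tau)=\Psi\big(z^-(\tau),w^-(\tau),z^+(\tau)\big)+o(1).\tag{4.8}$$
Here $z^-,w^-$ are the exact traces (3.4), extended by zero for $\tau<-1$.

### 4.3. Size of the reflected waves

Fix $t_0\in\mathcal Z$ and let
$$\mathcal B(r)=D^\varepsilon\cap\{|t-t_0|\le r,\ |x-S(t_0)|\le r\}.$$
Let $\zeta(r)$ and $\omega(r)$ be the upper limits, as $\varepsilon\to0$, of the oscillations of $z$ and of $w$ on $\mathcal B(r)$.

**Lemma 8.** *One has $\zeta(\ell_n)\le\delta^24^{-n}$ for all $n\ge-1$. Moreover $\omega(r)\to0$ as $r\to0$.*

*Proof.* Let $\mu(r)$ be the oscillation of $(z^-,w^-)$ on $[t_0-r,t_0+r]$. By (3.2) and (3.4), $\mu(\ell_n)\le C\delta2^{-n}$; for $n\le0$ this bound is trivial. By (4.8),
$$\omega(r)\le C\big(\mu(Cr)+\zeta(Cr)\big).\tag{4.9}$$
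We claim that, for $2r\le R\le\ell_{-1}$,
$$\zeta(r)\le C\Big(\frac rR+\delta\,\omega(CR)^2\Big).\tag{4.10}$$
Take two points of $\mathcal B(r)$, and follow 1-characteristics from them back to $\bar t=t_0-r$. Label the lines so that $\xi_1(\bar t)\le\xi_2(\bar t)$, and continue them as in §4.2. Then $h(\bar t)\le Cr$. Let $s=t_0-R$.

After time $s$ both lines lie in $\mathcal B(CR)$. By (C1), $z$ oscillates along each of them by at most $e=C\delta\,\omega(CR)^2+o(1)$. Let $\Delta$ be the value of $z$ at the chosen point of $\xi_2$ minus its value at the chosen point of $\xi_1$.

If the lines are stopped at a time $t_-\ge s$, then $|\Delta|\le Ce$, because a 1-fan centered in $\mathcal B(CR)$ has size at most $Ce$. Otherwise Lemma 5 gives
$$\Delta\le C(r/R+e),\qquad h(s)\le Cr+CR(|\Delta|+e),$$
and Lemma 6 gives
$$-\Delta\le2e+C\delta^2(r/R+|\Delta|+e).$$
This proves (4.10).

Now take $r=\ell_n$ and $R=c\,\ell_{n-1}$. From (4.9) and (4.10),
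$$\zeta(\ell_n)\le C\ell_{n-1}+C\delta\big(\delta2^{-n}+\zeta(\ell_{n-1})\big)^2\qquad(n\ge0).$$
The case $n=-1$ of the statement follows from (4.1). Since $\ell_{n-1}\le\delta^{4+4n}$, the other cases follow by induction when $\delta$ is small. The last assertion follows from (4.9). ∎

### 4.4. Absorption of the characteristics emitted in a gap

Near a gap of level $n$ the reflected waves have size $\delta^24^{-n}$, which is much less than the compression $\eta_n$ emitted there. We can therefore imitate the minimality argument behind the Lax formula for scalar laws.

**Lemma 9.** *Let $(t_0,t_1)$ be a bounded time gap. If $\varepsilon$ is small enough, depending on the gap, no 2-characteristic drawn from a time $t\ge1$ has its landing time in $[t_0,t_1]$.*

*Proof.* Let $n$ be the level of the gap. Put $\eta=\eta_n$, $\ell=\ell_n=t_1-t_0$ and $e=\delta^24^{-n}$. Then $e/\eta\le\delta/\theta$, which is as small as we wish.

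**Step 1: The emitted profile.** On the corresponding gap of $K$, the functions $Z$ and $Y\circ W$ have slope 1. By (3.4), for $t\in[t_0,t_1]$ both $z^-(t)-z^-(t_0)$ and $w^-(t)-w^-(t_0)$ have the form $\eta F\big((t-t_0)/\ell+O(\delta)\big)$. By Lemma 8, $z$ oscillates by at most $5e$ on $\mathcal B(\ell_{n-1})$. From (2.1), (4.8) and the uniform continuity of $F$ we get
$$\Big|w^+(t)-w^+(t_0)-\eta F\Big(\frac{t-t_0}\ell\Big)\Big|\le\frac{c_\varphi}4\,\eta\qquad\text{on }[t_0,t_1].\tag{4.11}$$

**Step 2: An almost closed form.** Suppose that $\xi$ lands at $\tau\in[t_0,t_1]$. Let $\hat u=(\hat z,\hat w)$ be the right trace of $u^\varepsilon$ there, and let $\hat\lambda=\lambda_2(\hat u)$. The covector $l=Dw(\hat u)$ is a left eigenvector for $\hat\lambda$. Set
$$v=l\cdot(u^\varepsilon-\hat u),\qquad g=l\cdot\big(f(u^\varepsilon)-f(\hat u)\big)-\hat\lambda v,\qquad y=x-\hat\lambda t .$$
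As a function of the state, $g$ vanishes at $\hat u$ together with its gradient, and $\partial_w^2g=\partial_w\lambda_2>0$ there. Hence, on $\mathcal B(\ell_{n-1})$,
$$v=w-\hat w+O\big((w-\hat w)^2+e^2\big),\qquad c(w-\hat w)^2-Ce^2\le g\le C(w-\hat w)^2+Ce^2 .\tag{4.12}$$
Each front satisfies the Rankine–Hugoniot conditions up to $C\varepsilon$ times its strength. So the form $\varpi=v\,dy-g\,dt$ has integral $o(1)$ over the closed path described next.

Let $P_0$ be the landing point. Let $P_1$ be the point of $S^\varepsilon$ at whichever of the times $t_0,t_1$ is farther from $\tau$. Let $P_2$ be the point of $\xi$ at time $\tau+\ell/e<1$. The path goes from $P_0$ to $P_1$ along the right side of $S^\varepsilon$, from $P_1$ to $P_2$ along a segment, and back to $P_0$ along $\xi$. It lies in the closure of $\mathcal B(\ell_{n-1})$, because $\ell/e=\ell_{n-1}^2/e\ll\ell_{n-1}$.

**Step 3: The three integrals.** Along $\xi$ we have $w=\hat w+o(1)$ and $\dot y=O(e)$. The integral of $\varpi$ there is $O(e^2\cdot\ell/e)=O(e\ell)$.

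Along the segment, $y$ changes by $O(\ell)$ in a time comparable to $\ell/e$, so $\dot y=O(e)$. By (4.12),
$$v\dot y-g\le Ce|w-\hat w|-c(w-\hat w)^2+Ce^2\le Ce^2 .$$
So the integral from $P_1$ to $P_2$ is at most $Ce\ell$.

Along $S^\varepsilon$ we have $\dot y=-\nu+O(\delta)$, where $\nu=\lambda_2(u_R)-s_0>0$. If $\tau$ is in the first half of the gap, then by (4.11) and the definition of $c_\varphi$,
$$\int_{P_0}^{P_1}\varpi=-\nu\int_\tau^{t_1}(w^+-\hat w)\,dt+O(\delta\eta\ell)\le-\frac{\nu c_\varphi}4\,\eta\ell .$$
If $\tau$ is in the second half, the main term is $-\nu\int_{t_0}^\tau(\hat w-w^+)\,dt$, and the same bound holds.

Adding the three contributions, we get $c\,\eta\ell\le Ce\ell+o(1)$. This is impossible when $\delta/\theta$ is small. ∎

### 4.5. Density of the jumps

Let $k=\partial_w\lambda_2(u_R)>0$, and set
$$\lambda_0=\lambda_2(u_R)-k\chi Z(0),\qquad a_0=\lambda_0-\tfrac23k\chi\delta,\qquad b_0=\lambda_0-\tfrac13k\chi\delta .$$

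**Proposition 10.** *For every $t\ge1$, the jump points of $u(t,\cdot)$ are dense in $(S(0)+a_0t,\ S(0)+b_0t)$.*

*Proof.* Suppose that $u(t,\cdot)$ is continuous on an open subinterval $J$. Fix $x_1<x_2$ in $J$. By (4.5) and the $L^1$ convergence, the second component of $u^\varepsilon(t,\cdot)$ converges locally uniformly on $J$.

For each $\varepsilon$ choose points $y_0<\dots<y_N$ off the fronts, with $y_0\to x_1$, $y_N\to x_2$ and mesh tending to zero. Draw non-crossing backward 2-characteristics from the points $(t,y_j)$. Their landing times satisfy $\tau_0\ge\dots\ge\tau_N$.

**Step 1: The landing times lie in $(0,t_*)$.** By (2.1), (4.1) and (4.8), a 2-characteristic landing at time $\tau$ has slope
$$\lambda_2(u_R)-k\chi z^-(\tau)+O(\theta\delta)$$
along its whole length. If $\tau\le0$, then $z^-(\tau)\le Z(0)$. At time $t$ the line is then on the right of $S^\varepsilon(0)+(\lambda_0-C\theta\delta)t$. If $\tau\ge t_*$, then $z^-(\tau)\ge Z(0)+\delta$. At time $t$ the line is then on the left of $S^\varepsilon(0)+(\lambda_0-k\chi\delta+C\theta\delta)t$. Both cases are excluded when $\theta$ is small.

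Along a subsequence, $\tau_0\to\tau'$ and $\tau_N\to\tau''\le\tau'$. By Lemma 9, both limits belong to $\mathcal Z$.

**Step 2: The case $\tau''<\tau'$.** There is then a time gap $(t_0,t_1)$ whose closure lies in $(\tau'',\tau')$. By Lemma 9, for small $\varepsilon$ there is an index $j$ with $\tau_{j+1}<t_0<t_1<\tau_j$. At time $\tau_j$ the two corresponding characteristics are at distance at least $c(t_1-t_0)$.

At time $t$ their distance is $o(1)$. So is the difference of their values of $w$, by uniform convergence. By (4.2) and (4.8), their distance is $o(1)$ on all of $[\tau_j,t]$. This is a contradiction.

**Step 3: The case $\tau''=\tau'$.** The characteristics from $y_0$ and $y_N$ are at distance $o(1)$ at time $\tau_0$. Their values of $w$ differ by $o(1)$, by Lemma 8 applied at $\tau'$. By (4.2), $y_N-y_0=o(1)$. This contradicts $x_1<x_2$. ∎

### 4.6. Proof of Theorem 1

The datum of $u$ at $t=-1$ is smooth except at the main shock. It remains to create this shock from a smooth datum without disturbing the construction.

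**Lemma 11.** *One has $u=u_R$ for $t\ge-1$ and $x>-s_0+\lambda_2(u_R)(t+1)$.*

*Proof.* Fix $t$ and let $a=z^-(t)$. Up to time $t$ we have $0\le z^-\le a$ and $0\le w^-\le10\theta a$. Let $m_z$ and $m_w$ be the suprema of $|z-z_R|$ and $|w-w_R|$ over $D^\varepsilon$ up to time $t$. By (C1) and (4.8),
$$m_z\le C\delta\,m_w^2,\qquad m_w\le C(a+m_z)+o(1).$$
Since $m_w\le C\delta$, it follows that $m_z\le C\delta a^2+o(1)$. Hence
$$w^+(t)-w_R\le-\tfrac12\chi a+C\theta a+C\delta a^2+o(1)\le o(1).$$
So $w\le w_R+o(1)$ in $D^\varepsilon$. The rightmost front of $u^\varepsilon$ has right state $u_R$, and therefore has speed at most $\lambda_2(u_R)+o(1)$. ∎

**Lemma 12.** *Consider a smooth datum with $w\equiv0$ and with $z$ nonincreasing, equal to $0$ for $x\le0$ and to $-\sigma$ for $x\ge1$. There is a point $(t_p,x_p)$ such that, for $t>t_p$, the entropy solution equals*
$$u_L\ \text{ if }\ \frac{x-x_p}{t-t_p}<s_0,\qquad\qquad u_R\ \text{ if }\ s_0<\frac{x-x_p}{t-t_p}<\lambda_2(u_R).$$

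*Proof.* In this proof the constants do not depend on $\sigma$. By (H2), the front tracking approximations of the sampled datum contain only 1-shocks and 2-rarefactions. The strengths of the 1-shocks add up to $\sigma$, and $w=O(\sigma^3)$ everywhere.

Suppose there are at least two 1-shocks, and let $a,a'$ be the strengths of the two extreme ones. They approach each other with speed
$$\partial_z\lambda_1(u_L)\Big(\sigma-\frac{a+a'}2\Big)+O(\sigma^2+\varepsilon)\ge c\sigma .$$
So all 1-shocks have merged by time $C/\sigma$. The resulting shock has left state $u_L$ and strength $\sigma$, hence right state $u_R$. All other fronts are 2-rarefactions on its right, with speed at least $\lambda_2(u_R)-\varepsilon$. Let $\varepsilon\to0$ along a subsequence for which the last merging points converge. ∎

*Proof of Theorem 1.* Rescale and translate the solution of Lemma 12, and call the result $u^p$. We arrange that its initial time is $-2$ and that its final shock lies on $x=s_0t$. We also arrange that the transition of the datum and the merging point lie within a small distance $r$ of $(-2,-2s_0)$. Then:

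- for $t\ge-2$, $u^p=u_L$ where $x<s_0t-Cr$;
- for $t\ge-1$, $u^p=u_L$ where $x<s_0t$, and $u^p=u_R$ where $s_0t<x<-s_0+c+\lambda_2(u_R)(t+1)$.

By (2.2) and item 1 of Lemma 3, for $-2\le t\le-1$ there is a strip of positive width where $U=u^p=u_L$. Take $U$ on the left of this strip and $u^p$ on its right.

By Lemma 11, for $t\ge-1$ there is a strip of width $c$ where $u=u^p=u_R$. Take $u$ on the left of this strip and $u^p$ on its right.

The two definitions agree at $t=-1$. Classical solutions are entropy solutions, by weak-strong uniqueness. So, by finite speed of propagation, the glued function is the entropy solution with its own datum at $t=-2$. This datum is $C^\infty$ and has compactly supported derivative. Its total variation and its distance from $u_*$ are at most $2\sigma$.

Shift the initial time to $0$, and fix $a_0<a<b<b_0$. By Proposition 10, the jumps are dense in $(at,bt)$ for all large $t$. Take $\sigma$ small compared to $\rho$. Then replace the solution $u(t,x)$ by $u(t/R,x/R)$, with $R$ large. This makes the first $m$ derivatives of the datum small and preserves the conclusion, with a larger $T_0$.

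For the last statement, join the datum slowly to $u_*$ outside a large interval. By finite speed of propagation, the solution is unchanged in the wedge up to time $2T_0$. ∎

## 5. Essential nomenclature

- $z,w$: Riemann coordinates of the first and second family.
- $u_L,u_R,s_0,\sigma$: states, speed and strength of the unperturbed main shock, §2.1.
- $\Phi_I,\Psi,\chi$: jump relations and reflection coefficient, §2.1.
- $S^\varepsilon,D^\varepsilon$: approximate main shock and the region on its right, §2.3.
- $K,\mathcal Z$: Cantor sets of focusing amplitudes and of focusing times, §3.1.
- $\eta_n,\ell_n$: amplitude and duration of a gap of level $n$, §3.1.
- $S,U$: main shock and smooth solution on its left, Proposition 4.
- $z^-,w^-$: exact left traces on $S$.
- $z^+,w^+$: right traces of $u^\varepsilon$ on $S^\varepsilon$.
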